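\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Ctop}{\mathcal{C}^{\mathrm{top}}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\title{On topological concordance and cabling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We investigate which concordance information about a knot $K$ survives in its $(p,1)$ cable. For every $K$ and all large $p$, we show that if the cable is topologically slice, then $K$ is algebraically slice. When $p$ is a prime power, the higher-order obstructions of Cochran, Orr and Teichner vanish for $K$ as well. The proof rests on a term, linear in $p$, in the von Neumann $\rho$-invariants of the cable. The same term shows that the cables of any knot which is not algebraically slice generate a subgroup of infinite rank in the topological concordance group. In homology spheres some restriction on $p$ is necessary: we exhibit a knot which is not algebraically slice and whose $(2,1)$ cable is smoothly slice in a homology ball.
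\end{abstract}

\maketitle

\section{Introduction}

Write $K_{p,q}$ for the cable of a knot $K$ which runs $p>0$ times along $K$ and $q$ times around it. Cabling respects concordance, both smooth and locally flat. In particular, if $K$ bounds a disk in the four-ball, then $p$ parallel copies of that disk can be joined by bands to give a disk for $K_{p,1}$. Hedden \cite{Hedden} estimated the Ozsv\'ath--Szab\'o invariant of cables, which was later determined by Hom \cite{Hom}, and he asked how much of the concordance class of $K$ can be read from invariants of its cables. Underlying any such question is a more basic one, which goes back to the work of Kawauchi \cite{Kawauchi80} and Miyazaki \cite{Miyazaki}.

\begin{question}\label{q:main}
If $K_{p,1}$ is slice, must $K$ be slice?
\end{question}

When $K_{p,1}$ is slice, $K$ is slice in a $\Z[1/p]$-homology ball \cite{CFHH}. Invariants of rational concordance, such as the signature function, must therefore vanish for $K$. The algebraic concordance class is not such an invariant. Cabling induces an endomorphism of the algebraic concordance group \cite{Kawauchi80}, and for even $p$ this endomorphism has a kernel, which contains the figure-eight knot. See \cite{ChaMemoir,KimWu} for this phenomenon. Thus it is not apparent that a knot with a slice cable should even satisfy the Fox--Milnor condition.

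Progress has come from special classes of knots. Miyazaki \cite{Miyazaki} showed that the even cables of fibered, negative amphichiral knots with irreducible Alexander polynomial are not ribbon. Dai, Kang, Mallick, Park and Stoffregen \cite{DKMPS} proved that the $(2,1)$ cable of the figure-eight knot is not smoothly slice, and Kang, Park and Taniguchi \cite{KPT1,KPT2} extended this to its other cables. For recent work on the ribbon version of the problem, see \cite{HomPark}.

Our aim is to treat all knots at once, and in the locally flat category. As in \cite{Hedden}, the structure becomes visible when the cabling parameter is large. From now on \emph{slice} means topologically slice, and $\Ctop$ is the topological concordance group. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot. There is a constant $N$ with the following property. If $K_{p,1}$ is slice for some $p>N$, then $K$ is algebraically slice. If this $p$ is a prime power, then the Cochran--Orr--Teichner obstructions of $K$ vanish to all orders.
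\end{theorem}

The last sentence is made precise in Definition \ref{def:cot}. It says that $K$ satisfies the conclusions which \cite{COT} draws from the existence of a slice disk: there is an infinite tower of solvable coefficient systems, in which the meridian generates the bottom stage, with metabolic Blanchfield forms and vanishing $\rho$-invariants. The method also applies to sums of cables.

\begin{theorem}\label{thm:indep}
Let $K\subset S^3$ be a knot which is not algebraically slice. There is a constant $N$ such that, for any prime powers $p_1,p_2,\ldots$ with $p_1>N$ and $p_{j+1}>Np_j$, the knots $K_{p_j,1}$ are linearly independent in $\Ctop$.
\end{theorem}

\begin{remark}
These theorems do not settle Question \ref{q:main}. We do not construct a slice disk for $K$, and $N$ depends on $K$. Theorem \ref{thm:homsphere} below shows that small values of $p$ cannot be handled without using a property of $S^3$ beyond its homology.
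\end{remark}

Both theorems come from following the longitude $\lambda$ of $K$, regarded as a curve in the complement of the cable. In the complement of a cabled disk, $\lambda$ is null-homotopic. We show that for large $p$ every slice disk comes close to this. For a group $H$, put $H^{(0)}=H$ and let $H^{(n+1)}$ be the kernel of $H^{(n)}\to H_1(H^{(n)};\Q)$. This is the \emph{rational derived series}.

\begin{theorem}\label{thm:long}
For every knot $K$ there is a constant $N$ such that the following holds. Let $p>N$, and let $G$ be the fundamental group of the complement of any slice disk for $K_{p,1}$. Then $\lambda\in G^{(n)}$ for all $n$. If the group of $K_{p,1}$ maps onto $G$, as it does for a ribbon disk, then $\lambda=1$ in $G$.
\end{theorem}

Here is the idea. Zero surgery on $K_{p,1}$ is the union of the exterior of $K$ and a Seifert fibered space, and the gluing involves $p$ Dehn twists along $\lambda$. If a coefficient system is non-trivial on $\lambda$, these twists contribute an amount proportional to $p$ to the $\rho$-invariant. All other contributions are bounded independently of $p$. Since $\lambda$ lies in the second derived subgroup of the knot group, no abelian or metabelian invariant sees this term. The strategy of making one term exceed a Cheeger--Gromov bound is due to Cochran and Teichner \cite{CT}, who produced the large term by infection.

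\subsection{Geometric Consequences}

\subsubsection{The subgroup generated by the cables of a knot}
Davis, Park and Ray \cite{DPR} constructed families of knots whose $(p,1)$ cables are linearly independent. Theorem \ref{thm:indep} requires nothing of the knot except a non-trivial algebraic concordance class, and that class may have finite order.

\begin{cor}\label{cor:rank}
If $K$ is not algebraically slice, then the knots $K_{2^j,1}$, $j\geq 1$, generate a subgroup of infinite rank in $\Ctop$.
\end{cor}

\subsubsection{Rationally slice knots}
Hom, Kang, Park and Stoffregen \cite{HKPS} used involutive knot Floer homology to find a $\Z^\infty$ subgroup of the smooth concordance group consisting of rationally slice knots. We obtain such a subgroup of $\Ctop$ from each member of a large class of knots, which includes the figure-eight knot.

\begin{cor}\label{cor:rational}
Let $K$ be a strongly negative amphichiral knot which is not algebraically slice. Then the subgroup of $\Ctop$ generated by the cables $K_{p,1}$ contains a copy of $\Z^\infty$ whose elements are represented by knots that are algebraically slice and smoothly slice in rational homology balls.
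\end{cor}

\subsubsection{Knots in homology spheres}
The proofs of Theorems \ref{thm:main} and \ref{thm:long} apply without change to knots in integral homology spheres and disks in integral homology balls. In that setting Question \ref{q:main} has a negative answer.

\begin{theorem}\label{thm:homsphere}
There is a knot $K$ in an integral homology sphere $Y$ such that $K$ is not algebraically slice, while $K_{2,1}$ bounds a smooth disk in an integral homology ball with boundary $Y$.
\end{theorem}

The manifold $Y$ is $\pm\frac12$ surgery on the figure-eight knot, which Fickle \cite{Fickle} showed to bound a contractible manifold. The construction uses a twisted $I$-bundle, as do Kawauchi's rational slice disks \cite{Kawauchi09}. It leaves us with the following.

\begin{question}
For knots in $S^3$, can the constant in Theorem \ref{thm:main} be taken independent of $K$?
\end{question}

\section{Proof of Theorems}

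\subsection{Notational Background}

For a knot $J$, let $M_J$ be the result of zero surgery. Fix $K$, with exterior $E$, meridian $\mu$, longitude $\lambda$ and Alexander polynomial $\Delta$ of degree $2d$. We abbreviate $M_{K_{p,1}}$ to $M_p$, so that $E\subset M_p$. The abelianization $\eps:\pi_1(M_p)\to\Z$ sends $\mu$ to $p$ and $\lambda$ to $0$. A tilde denotes an infinite cyclic cover, and $t$ generates its deck group.

\subsubsection*{The Milnor form}
A capped Seifert surface $\wh F\subset M_K$ lifts to a generator of $H_2(\wt M_K)\cong\Z$. On the $2d$-dimensional space $A=H^1(\wt M_K;\Q)=H^1(\wt E;\Q)$, the formula $b(u,v)=\langle u\cup v,[\wh F]\rangle$ defines a non-singular skew form \cite{Milnor}. It is preserved by the deck transformation, which we call $\theta$ to distinguish it from that of $\wt M_p$. We use two classical facts.

\begin{itemize}
\item[(A1)] The knot $K$ is algebraically slice if and only if $A$ has a $\theta$-invariant isotropic subspace of dimension $d$. The algebraic concordance group has no odd torsion \cite{Levine,Milnor}.
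\item[(A2)] The preimage of $E$ in $\wt M_p$ consists of $p$ copies of $\wt E$, which we call \emph{sheets}. Restriction to them gives an isomorphism
$$H^1(\wt M_p;\Q)\cong\bigoplus_{i\in\Z/p}A_i,\qquad A_i\cong A,$$
under which $t$ permutes the summands cyclically and $t^p$ acts on each by $\theta$. The characteristic polynomial of $t$ is $\Delta(t^p)$ \cite{LM}.
\end{itemize}

Let $\omega_i$ be the form on $H^1(\wt M_p;\Q)$ obtained by projecting to $A_i$ and applying $b$. The $\omega_i$ are the translates of $\omega_0$ by the powers of $t$.

\subsubsection*{Von Neumann $\rho$-invariants}
For a closed oriented three-manifold $M$ and a homomorphism $\phi:\pi_1(M)\to\Gamma$, the real number $\rho(M,\phi)$ is the difference between the $L^2$ and ordinary $\eta$-invariants \cite{CG}. We write $\rho(M,\Gamma)$ if $\phi$ is understood. It is additive under disjoint union and has the following properties; see \cite{CG,COT,LS,ChaBound}.

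\begin{itemize}
\item[(R1)] If $M=\partial X$ for a compact oriented topological four-manifold $X$ over which $\phi$ extends, then $\rho(M,\phi)=\sigma^{(2)}_\Gamma(X)-\sigma(X)$.
\item[(R2)] Composing $\phi$ with an injective homomorphism does not change $\rho$.
\item[(R3)] For each $M$ there is a constant $C_M$ with $|\rho(M,\phi)|\leq C_M$ for all $\Gamma$ and $\phi$.
\item[(R4)] Suppose $\phi$ is onto and $\Gamma_0\subset\Gamma$ is normal of finite index $n$, with associated cover $M_0\to M$. Then
$$\rho(M_0,\Gamma_0)=n\big(\rho(M,\Gamma)-\rho(M,\Gamma/\Gamma_0)\big).$$
\end{itemize}

Property (R4) holds because passing to a subgroup of index $n$ multiplies von Neumann traces by $n$. We also record a consequence of (R1).

\begin{itemize}
\item[(R5)] Let $X$ be built from $M\times I$ with one $1$-handle and one $2$-handle. For any coefficient system on $X$, the $\rho$-invariants of its two ends differ by at most $2$.
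\end{itemize}

Indeed, the intersection form factors through $H_2(X,M)$, whose ordinary and von Neumann dimensions are at most one.

\subsubsection*{Higher-order obstructions}
A group is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients. Such a group is torsion-free, and its rational group ring is an Ore domain \cite{COT}.

Let $\Pi$ be a group with an epimorphism to $\Z$, whose kernel we denote by $\Pi'$. For $n\geq0$ the group $\Gamma_n=\Pi/(\Pi')^{(n)}$ is PTFA. Let $\KK_n$ be the skew field of fractions of $\Q[\Pi'/(\Pi')^{(n)}]$. Inverting the non-zero elements of this subring in $\Q\Gamma_n$ gives a skew Laurent polynomial ring $R_n$ over $\KK_n$, which is a principal ideal domain. If $\pi_1(M_K)\to\Pi$ has non-trivial composition with the map to $\Z$, then $H_*(M_K;R_n)$ is finite-dimensional over $\KK_n$, and $H_1(M_K;R_n)$ carries a non-singular Blanchfield form with values in $\mathrm{Frac}(R_n)/R_n$ \cite[Section 2]{COT}.

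\begin{defn}\label{def:cot}
The Cochran--Orr--Teichner obstructions of $K$ \emph{vanish to all orders} if there are homomorphisms $\pi_1(M_K)\to\Pi\to\Z$, taking $\mu$ to $1$, such that for every $n\geq 0$:
\begin{enumerate}
\item $\rho(M_K,\Gamma_n)=0$;
\item the kernel of $H_1(M_K;R_n)\to H_1(\Pi;R_n)$ is its own annihilator under the Blanchfield form.
\end{enumerate}
\end{defn}

We will use the following case of \cite[Theorems 4.2 and 4.4]{COT}.

\begin{itemize}
\item[(COT)] If $M_K$ bounds a compact four-manifold $X$ with the rational homology of a circle, and $H_1(M_K;\Q)\to H_1(X;\Q)$ is an isomorphism, then (1) and (2) hold for $\Pi=\pi_1(X)$.
\end{itemize}

For the exterior of a slice disk, $\mu$ maps to $1$ and we get Definition \ref{def:cot}. For a rational slice disk, $\mu$ may map to a larger integer, and the conclusion is much weaker. For instance, when $\mu$ maps to $1$, condition (2) with $n=0$ says that $K$ is algebraically slice, and this fails for the rationally slice figure-eight knot.

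\subsubsection*{Null-bordisms}
Call a compact connected oriented topological four-manifold $V$ \emph{admissible} if $\chi(V)=\sigma(V)=0$, its boundary is a non-empty disjoint union of zero surgeries on knots, and $H_1(V;\Z)\cong\Z$ is generated by the meridian of each of these knots. The exterior of a slice disk is admissible. For a polynomial $h$, a subscript $h$ denotes the sum of the generalized eigenspaces of $t$ belonging to roots of $h$.

\begin{lemma}\label{lem:V}
Let $V$ be admissible.
\begin{enumerate}
\item If $\Gamma$ is PTFA and the abelianization of $\pi_1(V)$ factors through $\phi:\pi_1(V)\to\Gamma$, then $\rho(\partial V,\phi)=0$.
\item $H_*(\wt V;\Q)$ is finite-dimensional. No root of unity of prime power order greater than one is an eigenvalue of $t$ on $H_2(\wt V;\Q)$. If $\partial V$ is connected, $1$ is not an eigenvalue either.
\item Suppose $h\in\Q[t]$ has $h(1)\neq0$ and its set of roots is closed under inversion. Then the image of $H^1(\wt V;\Q)_h\to H^1(\partial\wt V;\Q)_h$ has half the dimension of the target.
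\end{enumerate}
\end{lemma}

\begin{proof}
These arguments are standard. Use coefficients in the skew field of $\Gamma$. The manifold $V$ and each boundary component have first Betti number one, so their $H_0$ and $H_1$ vanish by \cite[Propositions 2.9 and 2.11]{COT}. Hence $H_1(V,\partial V)=0$, and $H_3(V)=0$ by duality. As $\chi(V)=0$, we get $H_2(V)=0$. Thus $\sigma^{(2)}_\Gamma(V)=0$, which proves (1). The case $\Gamma=\Z$ gives finite-dimensionality in (2).

Now use rational coefficients in the cyclic cover. Duality and universal coefficients over $\Q[t^{\pm1}]$ give isomorphisms
\begin{equation}\label{eq:dual}
H_2(\wt V)\cong H_1(\wt V,\partial\wt V),\qquad H_2(\wt V,\partial\wt V)\cong H_1(\wt V)
\end{equation}
which invert $t$. Since $H_1(V;\Z)=\Z$, the element $t-1$ acts surjectively on $H_1(\wt V;\Z)$. This finitely generated module is therefore annihilated by an integer Laurent polynomial with value $1$ at $t=1$. Such a polynomial is divisible neither by $t-1$ nor by a cyclotomic polynomial of prime power order. The cokernel of $H_1(\wt V)\to H_1(\wt V,\partial\wt V)$ is $\ker(H_0(\partial\wt V)\to H_0(\wt V))$. It has trivial $t$-action, and is zero if $\partial V$ is connected. With \eqref{eq:dual} this proves (2).

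For (3), $t$ acts trivially on $H_2(\partial\wt V)$ and $H_0(\partial\wt V)$, so there is an exact sequence
$$0\to H_2(\wt V)_h\to H_2(\wt V,\partial\wt V)_h\to H_1(\partial\wt V)_h\to H_1(\wt V)_h\to H_1(\wt V,\partial\wt V)_h\to0.$$
By \eqref{eq:dual}, the kernel and image of $H_1(\partial\wt V)_h\to H_1(\wt V)_h$ have equal dimension. Now dualize.
\end{proof}

\subsection{The $\rho$-invariants of a cable}

The following estimate drives all of our results.

\begin{prop}\label{prop:rho}
There is a constant $C=C(K)$, and for each $p$ a sign $\delta=\pm1$, with the following property. Let $\phi:\pi_1(M_p)\to\Gamma$ be any homomorphism through which $\eps$ factors, and let $k\in\{1,2,\ldots,\infty\}$ be the order of $\phi(\lambda)$. Then
$$\left|\rho(M_p,\phi)-\delta\,\frac p3\Big(1-\frac1{k^2}\Big)\right|\leq C.$$
\end{prop}

The main term comes from a circle bundle. Let $B_e$ be the oriented circle bundle over the torus with Euler number $e$, and let $D_e$ be the disk bundle it bounds. Write
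$$\pi=\pi_1(B_e)=\langle a_1,a_2,z\mid z\text{ central},\ [a_1,a_2]=z^{\pm e}\rangle,$$
where $z$ is the fiber. Put $f_k(e)=\rho(B_e,\pi/\langle z^k\rangle)$ and $f_\infty(e)=\rho(B_e,\pi)$. Formulas of the following kind are well known; we include a derivation.

\begin{lemma}\label{lem:nil}
For $e>0$ and $1\leq k\leq\infty$, we have $f_k(e)=\frac e3\big(1-\frac1{k^2}\big)-1$.
\end{lemma}

\begin{proof}
For $k=1$ the coefficient system extends over $D_e$. The torus is $L^2$-acyclic and $\sigma(D_e)=1$, so $f_1(e)=-1$.

Next take $k=\infty$. A cyclic cover of the base of degree $e$ gives a cover $D_e\to D_1$, so $\rho(B_1,\Z/e)=\frac1e-1$ by (R1). Then (R4) yields
$$f_\infty(e)=ce-1,\qquad\text{where } c=f_\infty(1)+1.$$
To find $c$, consider the fiberwise double cover $B_1\to B_2$. Its deck involution $g$ extends over $D_1$, fixing a torus of square $1$, and $\sigma(g,D_1)=1$. Some positive number of copies of $B_1$ bound a manifold $X$ over which $g$ extends freely. Close up $X$ with copies of $D_1$. The $G$-signature of an involution of a closed four-manifold is the self-intersection of its fixed surface \cite{AS}, so $\sigma(g,X)=0$. Equivalently $\sigma(X)=2\sigma(X/g)$, and thus $\rho(B_2,\Z/2)=0$. Now (R4) gives $c-1=2(2c-1)$, so $c=\frac13$.

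For finite $k$, the elements $a_1^k,a_2^k,z^k$ generate a normal subgroup of $\pi$ of index $k^3$. The corresponding cover is $B_{ek}$, with fiber $z^k$. Apply (R4) to this cover with $\Gamma=\pi$ and with $\Gamma=\pi/\langle z^k\rangle$, and subtract. We get
$$\frac{ek}{3}=f_\infty(ek)-f_1(ek)=k^3\big(f_\infty(e)-f_k(e)\big),$$
which is the stated formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rho}]
We pass from $M_p$ to a manifold independent of $p$ by two small cobordisms. Let $\Sigma_{g,n}$ be the surface of genus $g$ with $n$ boundary circles.

\smallskip
\noindent\emph{The Seifert piece.} A tubular neighborhood of $K$ has a Seifert fibration in which $K_{p,1}$ is a regular fiber and the core $x$ is a fiber of multiplicity $p$. Removing fibered neighborhoods of these two curves leaves $\Sigma_{0,3}\times S^1$. Thus
$$M_p=E\cup(\Sigma_{0,3}\times S^1)\cup V_1\cup V_2,$$
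where $V_1$ is a neighborhood of $x$ and $V_2$ is the surgery solid torus. Denote the regular fiber by $\eta$. On $\partial E$ we have $\eta=\mu+p\lambda$. On $\partial V_2$ we have $\eta=\ell+pm$, where $\ell$ and $m$ are the longitude and meridian of the cable.

Both $\lambda$ and $m$ meet $\eta$ once, so we can choose the section $\Sigma_{0,3}$ to have boundary $\lambda$ on $\partial E$ and $c_2=m$ on $\partial V_2$. Let $c_1\subset\partial V_1$ be its third boundary curve. The first homology of the cable space $(\Sigma_{0,3}\times S^1)\cup V_1$ is free on $\lambda$ and $m$, and $x=\lambda+m$ because $x$ links the cable once. The class of $c_1$ is a multiple of $x$ and has the form $\pm\lambda\pm m$. So we may orient $c_1$ to be homologous to $x$ in $V_1$, and then $\partial\Sigma_{0,3}=\pm(c_1-c_2-\lambda)$. For $i=1,2$, the curve $c_i$ is a longitude of $V_i$, and $\eta-pc_i$ is its meridian.

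It follows that the map $\partial V_1\to\partial V_2$ given by $c_1\mapsto c_2$ and $\eta\mapsto\eta$ reverses the boundary orientations and extends to a diffeomorphism $V_1\to V_2$.

\smallskip
\noindent\emph{First cobordism.} Attach $V_1\times I$ to the top of $M_p\times I$, along $V_1$ at one end and, by this diffeomorphism, along $V_2$ at the other. This amounts to one $1$-handle and one $2$-handle. The new boundary is
$$M_p'=E\cup(\Sigma_{1,1}\times S^1),$$
where $\partial\Sigma_{1,1}$ is glued to $\lambda$ and the circle factor $\eta$ is glued to $\mu+p\lambda$.

Since $\eps(x)=\eps(m)=1$, both $\phi(x)$ and $\phi(m)$ have infinite order. So $\Gamma$ embeds in the HNN extension $\Gamma_1$ in which they become conjugate, and $\phi$ extends to a map from the group of the cobordism to $\Gamma_1$. By (R2) and (R5),
\begin{equation}\label{eq:first}
|\rho(M_p',\Gamma_1)-\rho(M_p,\phi)|\leq2.
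\end{equation}

\smallskip
\noindent\emph{Second cobordism.} View a collar of $\partial E$ in $M_p'$ as a circle bundle over an annulus, with fiber $\lambda$. Relative to the section $\mu$ at one end and the section $\eta=\mu+p\lambda$ at the other, its Euler number is $\pm p$. Take the fiber sum of this collar with $B_e$, where $e=\mp p$ is chosen to make the relative Euler number zero. The result is
$$M^+=E\cup(\Sigma_{1,2}\times S^1)\cup(\Sigma_{1,1}\times S^1).$$
The circle factor of the middle piece is glued to $\lambda\subset\partial E$ and to $\partial\Sigma_{1,1}$. The two boundary curves of $\Sigma_{1,2}$ are glued to $\mu$ and to $\eta$. This description does not involve $p$, so $M^+$ depends only on $K$.

The fiber sum is realized by attaching $S^1\times D^2\times I$ to $(M_p'\sqcup B_e)\times I$, which again amounts to one $1$-handle and one $2$-handle. The element $\phi(\lambda)\in\Gamma_1$ and the fiber $z\in\pi/\langle z^k\rangle$ both have order $k$, where we read $\langle z^\infty\rangle$ as the trivial group. Amalgamate the two groups along these cyclic subgroups to obtain $\Gamma_2$. Both factors embed in $\Gamma_2$, and the coefficient systems extend over the cobordism. By (R2) and (R5),
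\begin{equation}\label{eq:second}
|\rho(M^+,\Gamma_2)-\rho(M_p',\Gamma_1)-f_k(e)|\leq2.
\end{equation}

Finally, $|\rho(M^+,\Gamma_2)|\leq C_{M^+}$ by (R3). Since $B_{-e}=-B_e$, Lemma \ref{lem:nil} together with \eqref{eq:first} and \eqref{eq:second} proves the proposition, with $C=C_{M^+}+5$ and $\delta=-e/p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:long}}

Let $W$ be the exterior of a slice disk for $K_{p,1}$, with $G=\pi_1(W)$. For $n\geq1$, the group $G/G^{(n)}$ is PTFA, so $\rho(M_p,G/G^{(n)})=0$ by Lemma \ref{lem:V}(1). If $\lambda\notin G^{(n)}$, its image has infinite order, and Proposition \ref{prop:rho} gives $p\leq3C$. This proves the first assertion.

Now assume that the knot group, and hence $\pi_1(M_p)$, maps onto $G$. Let $\pi_1(E)$ have $r$ generators. The complement of $E$ in $M_p$ is Seifert fibered over a disk with two singular fibers, so its group has two generators. Thus $G$ has $r+2$ generators, and the $L^2$-Betti numbers of the universal cover of $W$ satisfy $b_1^{(2)}\leq r+2$. Surjectivity gives $H_1(W,M_p;\Z G)=0$, so $b_3^{(2)}=0$ by duality. As $\chi(W)=0$, we conclude that $b_2^{(2)}\leq r+2$. By (R1), $|\rho(M_p,G)|\leq r+2$. If $\lambda\neq1$, then $k\geq2$ in Proposition \ref{prop:rho}, and so $p/4\leq C+r+2$. The theorem holds with $N=4(C+r+2)$. \qed

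\subsection{Proof of Theorem \ref{thm:main}}

We must turn information about $\lambda$ into information about a single sheet. Let $V$ be admissible, with $M_p$ among its boundary components. Put $G=\pi_1(V)$ and $G'=\pi_1(\wt V)$. Let $H$ be a normal subgroup of $G$ with $\lambda\in H\subset G'$. Then $\pi_1(E)\to G/H$ factors through $\pi_1(M_K)$, so the class $[\wh F]\in H_2(\wt M_K)$ has an image
$$\zeta\in H_2(G'/H;\Q).$$
Conjugation makes this group, and also
$$Q(H)=(H/[G',H])\otimes\Q,$$
into $\Q[t^{\pm1}]$-modules. The element $\mu$ acts as $t^p$, and it fixes both $[\wh F]$ and $\lambda$. So $t^p$ fixes $\zeta$ and the class $[\lambda]\in Q(H)$.

\begin{lemma}\label{lem:surface}
Suppose $[\lambda]=0$ in $Q(H)$. Let $e$ be a divisor of $p$ which is $1$ or a prime power. Then
$$\zeta_e=\sum_{j=0}^{p/e-1}t^{ej}\zeta$$
is fixed by $t$. If $\partial V$ is connected, then $\zeta_e=0$.
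\end{lemma}

\begin{proof}
Stallings' exact sequence \cite{Stallings}
\begin{equation}\label{eq:stallings}
H_2(G';\Q)\to H_2(G'/H;\Q)\to Q(H)\to H_1(G';\Q)
\end{equation}
is $t$-equivariant. The middle map sends $\zeta$ to $\pm[\lambda]$, since $\zeta$ is represented by a surface in $\wt V$ with boundary $\lambda$. Hence $\zeta_e$ lies in the image of $H_2(G';\Q)$, and this image is a quotient of $H_2(\wt V;\Q)$. Since $t^e\zeta_e=\zeta_e$, the class $\zeta_e$ is a sum of complex eigenvectors whose eigenvalues are $e$-th roots of unity. Lemma \ref{lem:V}(2) finishes the proof.
\end{proof}

The case in which $G'/H$ is abelian has a concrete meaning. Let $U\subset H^1(\wt V;\Q)$ be a $t$-invariant subspace, and let $H$ be the kernel of the evaluation map $G'\to U^*$. Then $H_2(G'/H;\Q)=\Lambda^2U^*$ is the space of skew forms on $U$, and
\begin{equation}\label{eq:forms}
\text{the translates of $\zeta$ are the pullbacks to $U$ of the forms $\omega_i$.}
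\end{equation}

Now take $N$ from Theorem \ref{thm:long}. Let $p>N$, and let $V=W$ be the exterior of a slice disk for $K_{p,1}$. Here $G'=G^{(1)}$. By Theorem \ref{thm:long}, $[\lambda]=0$ in $Q(G^{(n)})$ for all $n\geq1$.

\subsubsection*{Algebraic sliceness}
Write $p=ew$, with $e$ a power of $2$ and $w$ odd. Take $U=H^1(\wt W;\Q)$, so that $H=G^{(2)}$. Let $L$ be the image of $U$ in $H^1(\wt M_p;\Q)$. It is $t$-invariant, and it has dimension $dp$ by Lemma \ref{lem:V}(3) with $h=\Delta(t^p)$. By Lemma \ref{lem:surface} and \eqref{eq:forms}, the form $\sum_{i\equiv0\ (e)}\omega_i$ vanishes on $L$. So the projection $L_0$ of $L$ to
$$\bigoplus_{i\equiv 0\ (e)}A_i\cong A^{\oplus w}$$
is isotropic for $b^{\oplus w}$. It is also invariant under $t^p=\theta^{\oplus w}$.

The space $L$ embeds in the direct sum of its projections to the $e$ residue classes of sheets, and each projection is a translate of $L_0$. Thus $\dim L_0\geq dp/e=dw$. By (A1), the sum of $w$ copies of $K$ is algebraically slice. Since $w$ is odd, so is $K$.

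\subsubsection*{Higher order}
Assume now that $p$ is a prime power. Attach a $2$-handle to $W$ along $\lambda\subset\partial E$, framed by the torus. The new boundary is the connected sum of the two pieces of $M_p$, each filled along $\lambda$. This is $M_K\#(S^1\times S^2)$, because the $(p,1)$ cable of the unknot is unknotted. Attach a $3$-handle along the non-separating sphere to obtain $X$, with $\partial X=M_K$. The $2$-handle creates one class in $H_2$, represented by $\wh F$, and the $3$-handle kills $p$ times this class. So $X$ has the rational homology of a circle, and (COT) applies to $\pi_1(X)=G/\langle\!\langle\lambda\rangle\!\rangle$. However, $\mu$ maps to $p\in\Z$.

Let $\Pi\subset\pi_1(X)$ be the preimage of $p\Z$, with its map to $p\Z\cong\Z$. Then $\pi_1(M_K)$ maps into $\Pi$, and $\mu$ goes to $1$. We claim that $\Pi$ satisfies Definition \ref{def:cot}. Condition (1) follows from (COT) and (R2). By Theorem \ref{thm:long},
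$$\Pi'/(\Pi')^{(n)}=G'/G^{(n+1)}\qquad\text{for all }n.$$

Fix $n$ and put $\KK=\KK_n$. Let $R=\KK[t^{\pm p}]$ and $\overline R=\KK[t^{\pm1}]$ be the skew Laurent rings belonging to $\Pi$ and $\pi_1(X)$. The second is free of rank $p$ over the first. Put
$$\mathcal A=H_1(M_K;R)=H_1(\wt M_K;\KK),$$
and let $P$ be the kernel of the map from $\mathcal A$ to $H_1(\Pi;R)=H_1(\Pi';\KK)=H_1(X;\overline R)$. We have $H_1(M_K;\overline R)=\mathcal A\otimes_R\overline R$, with the extended Blanchfield form. By (COT), the kernel $\overline P$ of its map to $H_1(X;\overline R)$ is self-annihilating, and so has half the dimension over $\KK$. Clearly $P\otimes_R\overline R\subset\overline P$.

It suffices to prove that
\begin{equation}\label{eq:half}
\dim_\KK P\geq\tfrac12\dim_\KK\mathcal A.
\end{equation}
Indeed, \eqref{eq:half} forces $\overline P=P\otimes_R\overline R$. Since $\mathrm{Frac}(R)/R$ embeds in $\mathrm{Frac}(\overline R)/\overline R$, an element of $\mathcal A$ then annihilates $P$ exactly when it annihilates $\overline P$. This happens exactly when it lies in $\overline P\cap\mathcal A=P$.

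To prove \eqref{eq:half} we use Milnor duality \cite{Milnor} with twisted coefficients: the map
$$\cap\,[\wh F]:H^1(\wt M_K;\KK)\to H_1(\wt M_K;\KK)$$
is an isomorphism. We recall why. There is an exact sequence of coefficients
$$0\to R\to\KK((\mu))\oplus\KK((\mu^{-1}))\to\KK[[\mu,\mu^{-1}]]\to0,$$
whose last term consists of doubly infinite series. The two middle summands are skew fields containing $R$, so $M_K$ is acyclic over them. Hence the connecting map from $H^1(M_K;\KK[[\mu,\mu^{-1}]])=H^1(\wt M_K;\KK)$ to $H^2(M_K;R)\cong H_1(\wt M_K;\KK)$ is an isomorphism. It is computed by cutting off a cocycle along $\wh F$ and taking the coboundary, so it is $\pm\cap[\wh F]$.

Let $H=G^{(n+2)}$, and let $j$ be the map from $\wt M_K$ to the classifying space of $G'/H=\Pi'/(\Pi')^{(n+1)}$. By the definition of the rational derived series, $H_1(\Pi';\KK)=H_1(G'/H;\KK)$. Thus $P$ is the kernel of $j_*$ on $H_1(\wt M_K;\KK)$. Lemma \ref{lem:surface} with $e=p$ gives $j_*[\wh F]=\zeta=0$. So for every $u\in H^1(G'/H;\KK)$,
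$$j_*\big(j^*u\cap[\wh F]\big)=u\cap\zeta=0.$$
Therefore $\cap[\wh F]$ embeds the image of $j^*$ in $P$. Over a skew field the images of $j^*$ and $j_*$ have the same dimension, namely $\dim\mathcal A-\dim P$. This proves \eqref{eq:half}, and with it the theorem. \qed

\subsection{Proof of Theorem \ref{thm:indep}}

Since $K$ is not algebraically slice, $d\geq1$. We begin with a dimension estimate.

\begin{lemma}\label{lem:dim}
Let $Z\subset H^1(\wt M_p;\Q)$ be a $t$-invariant subspace on which the forms $\omega_i$ all agree. Then $\dim Z\leq p(d-1)+2d$.
\end{lemma}

\begin{proof}
The common form is $t$-invariant and has rank at most $2d$. Its radical $Z_0\subset Z$ is therefore $t$-invariant, of codimension at most $2d$. The projection of $Z_0$ to each $A_i$ is $\theta$-invariant and isotropic, so it has dimension at most $d-1$ by (A1). Hence $\dim Z_0\leq p(d-1)$.
\end{proof}

Take $N=\max\{16d^2,\,12(d+1)C\}$, with $C$ from Proposition \ref{prop:rho}. Suppose that $J=\#_{j\leq r}\,n_jK_{p_j,1}$ is slice, with $n_r\neq0$. We may assume $n_r>0$. Write $n=n_r$ and $p=p_r$.

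Start with the product of an interval and the disjoint union of the zero surgeries on the summands of $J$. Join the components by $1$-handles, and attach the same number of zero-framed $2$-handles identifying the meridians. This is the usual cobordism to $M_J$. Its Euler characteristic is zero, and its second homology comes from the boundary. Capping it with the exterior of a slice disk gives an admissible manifold $V$. The boundary of $V$ consists of $n$ copies of $M_p$, which we call \emph{large}, and copies of $\pm M_{p_j}$ with $j<r$, which we call \emph{small}. Let $G=\pi_1(V)$ and $G'=\pi_1(\wt V)$.

We will construct a coefficient system which is abelian on each small component, and non-trivial on $\lambda$ in a definite proportion of the large ones.

\subsubsection*{The coefficient system}
Let $h$ be the largest divisor of $\Delta(t^p)$ that is coprime to $\Delta(t^{p_j})$ for all $j<r$. It satisfies the hypothesis of Lemma \ref{lem:V}(3). Since $\sum_{j<r}p_j\leq2p/N$, these other polynomials have at most $4dp/N$ roots in total. Each root of $\Delta(t^p)$ has multiplicity at most $2d$. Hence
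\begin{equation}\label{eq:degh}
\deg h\geq2dp-8d^2p/N\geq2dp-p/2.
\end{equation}

Put $U=H^1(\wt V;\Q)_h$, and let $H$ be the kernel of $G'\to U^*$. By \eqref{eq:stallings}, the module $Q(H)$ is finite-dimensional. Let $H_0$ be the kernel of the composition
$$H\to Q(H)\to Q(H)_{t^p-1},$$
in which the second map is projection to a primary summand. Then $H_0$ is normal in $G$. The group $\Gamma=G/H_0$ is PTFA, since $G/G'$, $G'/H$ and $H/H_0$ are torsion-free abelian. Let $\phi:G\to\Gamma$ be the quotient map.

Let $M$ be a small component. By the choice of $h$, the classes in $U$ vanish on $\wt M$, so $\pi_1(\wt M)$ maps into $H$. The resulting module map $H_1(\wt M;\Q)\to Q(H)_{t^p-1}$ is zero. This is because $p$ is a prime power and $\Delta(1)=\pm1$, so that $\Delta(t^{p_j})$ and $t^p-1$ are coprime. Thus $\phi$ is abelian on $M$, and (R2) gives
\begin{equation}\label{eq:small}
\rho(M,\phi)=\rho(M,\eps).
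\end{equation}

\subsubsection*{Counting longitudes}
Each large component contains a copy of $\lambda$, which lies in $[G',G']\subset H$. Its class in $Q(H)$ is fixed by $t^p$, so it belongs to the summand $Q(H)_{t^p-1}$. Hence $\phi(\lambda)=1$ exactly when $[\lambda]=0$ in $Q(H)$. Let $n'$ be the number of large components with $\phi(\lambda)\neq1$.

Let $L$ be the image of $U$ in $H^1(\partial\wt V;\Q)$. It is supported on the large components. By Lemma \ref{lem:V}(3) and \eqref{eq:degh},
$$\dim L=\tfrac12\,n\deg h\geq n(dp-p/4).$$
Consider a large component with $\phi(\lambda)=1$. Lemma \ref{lem:surface} with $e=p$ shows that its class $\zeta$ is fixed by $t$. By \eqref{eq:forms}, the forms $\omega_i$ agree on the projection of $L$ to this component, so Lemma \ref{lem:dim} bounds the dimension of that projection. On each of the other $n'$ large components, the projection has dimension at most $2dp$. Therefore
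$$n(dp-p/4)\leq n\big(p(d-1)+2d\big)+n'(d+1)p.$$
Since $p>8d$, this gives
\begin{equation}\label{eq:count}
n'\geq\frac{n}{2(d+1)}.
\end{equation}

\subsubsection*{The contradiction}
By Lemma \ref{lem:V}(1), both $\rho(\partial V,\phi)$ and $\rho(\partial V,\eps)$ vanish. Subtracting and using \eqref{eq:small}, we obtain
$$\sum_{M\text{ large}}\big(\rho(M,\phi)-\rho(M,\eps)\big)=0.$$
The large components are all the same oriented manifold, so they share the sign $\delta$ of Proposition \ref{prop:rho}. As $\Gamma$ is torsion-free, each term is within $2C$ of $\delta p/3$ if $\phi(\lambda)\neq1$, and within $2C$ of zero otherwise. Thus $n'p/3\leq2nC$. With \eqref{eq:count} this yields $p\leq12(d+1)C$, contrary to the choice of $N$. \qed

\subsection{Proof of Theorem \ref{thm:homsphere}}

In this subsection $E$ is the exterior of the figure-eight knot, with its usual meridian $\mu_0$ and longitude $\lambda$. It has a free, orientation-reversing involution $\iota$, whose quotient is the compact core of the Gieseking manifold. This quotient has the integral homology of a circle. In angular coordinates along $\mu_0$ and $\lambda$, the action on $\partial E$ is $\iota(\alpha,\beta)=(\alpha+\pi,-\beta)$. Let
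$$W=(E\times[-1,1])\big/\,(y,s)\sim(\iota y,-s).$$
This is a smooth orientable four-manifold with the homology of a circle. The map $H_1(E)\to H_1(W)$ has image of index two, and
$$\partial W=E\cup S,\qquad S=(\partial E\times[-1,1])/\!\sim.$$

Rotation in $\alpha$ gives $S$ a Seifert fibration over a disk. The regular fiber is $\mu_0$, and there are two singular fibers $x$ and $m$, each of multiplicity two. Since $2m=\mu_0$ in homology, $m$ generates $H_1(W)$.

On the boundary of a neighborhood of $m$, the regular fiber runs twice along $m$. So some framing curve for $m$ meets the regular fiber once. Attach a $2$-handle to $W$ along $m$ with this framing. The result is an integral homology ball. Its boundary is a homology sphere $Y=E\cup S'$, where $S'$ is Seifert fibered over a disk with the single singular fiber $x$. Thus $S'$ is a solid torus with core $x$. Let $K\subset Y$ be this core.

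The exterior of $K$ is $E$, so $K$ has Alexander polynomial $t-3+t^{-1}$ and is not algebraically slice. The boundary of the cocore of the $2$-handle is a regular fiber of $S'$. It is therefore a cable $K_{2,q}$, and it bounds a smooth disk in the homology ball. The regular fiber on $\partial E$ is $\mu_0$, which generates $H_1(E)$, so $q=\pm1$. The meridian of $K$ then has slope $\pm\frac12$ in the basis $\mu_0,\lambda$. Reversing the orientation of $Y$ if necessary, we have $q=1$. \qed

\section{Proof of Corollaries}

Both corollaries are applications of Theorem \ref{thm:indep}.

\bigskip
\noindent{\bf Proof of Corollary \ref{cor:rank}.} Let $N$ be the constant of Theorem \ref{thm:indep}, and choose $a$ with $2^a>N$. The sequence $p_j=2^{aj}$ satisfies the hypothesis of that theorem, so the knots $K_{p_j,1}$ are linearly independent. \qed

\bigskip
\noindent{\bf Proof of Corollary \ref{cor:rational}.} By \cite{Kawauchi09}, $K$ bounds a smooth disk in a rational homology ball. The framing of this disk restricts to the Seifert framing of $K$. Joining $p$ parallel copies by bands therefore gives a smooth disk for $K_{p,1}$ in the same ball.

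The knot $K\#K$ is slice, and $(p,1)$ cabling is a homomorphism on algebraic concordance classes \cite{Kawauchi80}. Hence $K_{p,1}\#K_{p,1}$ is algebraically slice. With $p_j$ as in the previous proof, the knots $K_{p_j,1}\#K_{p_j,1}$ freely generate the required subgroup. \qed

\end{document}
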